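\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bR}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\bE}{\mathbf E}
\newcommand{\bF}{\mathbf F}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Full regularity of optimal interfaces]{Full regularity of optimal interfaces in planar composite materials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the optimal design problem with perimeter penalization in two dimensions. We prove that the optimal interface has no interior singular points, whatever the ratio of the two conductivities. This answers a question left open by the work of Ambrosio--Buttazzo, Lin, and Larsen. The result holds for almost minimizers and for any finite number of ordered anisotropic materials, whose interfaces may touch. The proof combines a comparison with laminates and a Liouville theorem for entire minimizers. As an application, we show that planar designs of least energy or least compliance have $C^{1,1}$ interfaces and locally Lipschitz potentials.
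\end{abstract}

\maketitle

\section{Introduction}

This paper deals with composites whose geometry is selected by a minimization. In the model problem, two materials with conductivities $0<\alpha<\beta$ are to be placed in a domain $\cD\subset\bR^d$. One minimizes
\begin{equation}\label{model}
\int_{\cD}\Big((\alpha\chi_E+\beta\chi_{\cD\setminus E})|Du|^2-2fu\Big)\,dx+\gamma P(E;\cD)
\end{equation}
over sets $E$ and functions $u$ with given boundary values, possibly with a constraint on $|E|$. The perimeter $P$ prevents the formation of microstructure. We ask whether the optimal interface is regular at every interior point when $d=2$.

The problem was introduced by Ambrosio and Buttazzo \cite{ab} and by Lin \cite{lin}. They proved that an optimal set is equivalent to an open set and that $u$ is H\"older continuous. Lin also showed that the interface is regular outside a closed $\cH^{d-1}$-null set. More general energies were treated in \cite{kl,ar}, and volume constraints in \cite{ef}. De Philippis and Figalli \cite{df} and Fusco and Julin \cite{fj} proved that the singular set has dimension strictly less than $d-1$. The difficulty is that the natural bound $\int_{B_r}|Du|^2\le Nr^{d-1}$ puts the bulk energy at the same order as the perimeter. When $\beta/\alpha$ is close to $1$ the bulk energy decays faster, and the theory of almost minimal surfaces applies \cite{ef}.

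More is known in the plane. Larsen \cite{la1,la2} proved that distinct components of the optimal set are at positive distance and have $C^1$ boundaries. He raised the question of full regularity, the remaining obstacle being that infinitely many components might accumulate at a point. Lamberti and Lemenant \cite{ll} sharpened the distance estimate and obtained full regularity when $\beta/\alpha\le4$. To our knowledge, the question has remained open for large contrast.

A parallel theory concerns composites with prescribed interfaces. Solutions in a laminate, that is, a medium depending on one variable, are Lipschitz \cite{ckv,d}. Li and Vogelius \cite{lv} and Li and Nirenberg \cite{ln} bounded the gradient independently of the distances between $C^{1,\mu}$ interfaces. Dong and Xu \cite{dx1,dx2} reached $C^{1,\mathrm{Dini}}$ interfaces and parabolic systems. Their method compares the medium with a laminate, in a frame that depends on the point. It rests on two facts: the tangential derivatives and the normal flux are regular in a laminate however thin its layers are, and the two media need only be close in measure.

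In Theorem \ref{thm reg} we prove full interior regularity in the plane for every contrast. The theorem goes beyond \eqref{model} in two further respects. It applies to almost minimizers. It also allows any finite number of anisotropic materials with ordered conductivities, so that several unknown interfaces may touch or overlap. We make no claim about $d\ge3$ or about the behavior at $\partial\cD$.

The proof has two parts. In the first, we apply the comparison of \cite{dx1,dx2} to interfaces of which no regularity is known in advance. When the scaled bulk energy is small, minimality makes the medium close in measure to a laminate, and the bulk energy then decays faster than the perimeter. For a single interface, decay estimates of this kind appear in \cite{lin,df,fj}.

In the second part we show that the scaled bulk energy does become small at every point. This follows from a Liouville theorem, Theorem \ref{thm liou}. In an entire minimizer, the complement of the best conductor has convex components; compare \cite{la2,ff}. The criterion from the first part, used both at small and at large scales, shows that these components are bounded and isolated unless the potential is constant. We then translate one component together with its polarization field, in the sense of Hashin and Shtrikman \cite{hs}. The energy changes by a harmonic function of the displacement minus two nonnegative terms, and the maximum principle forces the field to vanish. This is a form of Earnshaw's theorem \cite{ea}, which Braunbek \cite{br} extended to polarizable bodies. To our recollection, translations of an isolated piece have also been used in recent work on the planar Mumford--Shah problem. We claim no novelty for the device itself.

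As an application, Theorem \ref{thm app} gives $C^{1,1}$ interfaces and a locally bounded gradient for minimizers of \eqref{model} and for designs of least compliance.

The letter $N$ stands for constants that may change between occurrences. Unless another dependence is indicated, they depend only on the parameters $m,\nu,\gamma_j,\kappa$ of Section \ref{sec main} and on the constant $K$ in \eqref{growth}.

Section \ref{sec main} contains the setting and the main results. Section \ref{sec prelim} collects known facts and basic estimates. The regularity criterion is proved in Section \ref{sec eps}, and the two main theorems in Section \ref{sec proofs}. The application is given in Section \ref{sec app}.

\section{Problem formulation and main results}\label{sec main}

\subsection{Problem formulation}
Let $\cD\subset\bR^2$ be open. Fix an integer $m\ge1$, numbers $\gamma_1,\dots,\gamma_m>0$, and constant symmetric $2\times2$ matrices $A_1,\dots,A_{m+1}$ such that, for some $\nu\in(0,1)$,
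\begin{equation}\label{order}
\nu I\le A_1,\qquad A_j+\nu I\le A_{j+1}\quad(1\le j\le m),\qquad A_{m+1}\le\nu^{-1}I.
\end{equation}
Since $\nu$ may be arbitrarily small, this does not restrict the contrast. We write $A[\xi]=A\xi\cdot\xi$.

A \emph{design} is a family $\bE=(E_1,\dots,E_m)$ of sets of locally finite perimeter in $\cD$ with $E_1\subset\dots\subset E_m$. Put $E_0=\emptyset$, $E_{m+1}=\cD$, and $A_{\bE}=A_j$ on $E_j\setminus E_{j-1}$. For $u\in W^1_{2,\mathrm{loc}}(\cD)$ and a Borel set $G$, let
$$
\cF(\bE,u;G)=\int_GA_{\bE}[Du]\,dx+\sum_{j=1}^m\gamma_jP(E_j;G).
$$
The principal part of \eqref{model} is the case $m=1$, $A_1=\alpha I$, $A_2=\beta I$. A \emph{competitor} for $(\bE,u)$ in a ball $B$ is a pair $(\bF,v)$ of the same kind that agrees with $(\bE,u)$ a.e.\ outside $B$.

\begin{definition}
Let $\kappa\in(0,1)$ and $\Lambda\ge0$. We call $(\bE,u)$ an \emph{almost minimizer} in $\cD$ if
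\begin{equation}\label{almost}
\cF(\bE,u;\overline B)\le\cF(\bF,v;\overline B)+\Lambda r^\kappa\big(r+\cF(\bE,u;\overline B)\big)
\end{equation}
for every ball $B$ of radius $r$ with $\overline B\subset\cD$ and every competitor in $B$. If $\Lambda=0$, we call it a \emph{minimizer}.
\end{definition}

For a set $E$ of locally finite perimeter, $\partial E$ denotes the support of $|D\chi_E|$. We say that $E$ has \emph{$C^{1,\mu}$ boundary} in an open set $U$ if, near each point of $\partial E\cap U$, it is the subgraph of a $C^{1,\mu}$ function, up to a rotation and a null set.

\subsection{Main results}
The first theorem says that the singular set is empty.

\begin{theorem}\label{thm reg}
Let $(\bE,u)$ be an almost minimizer in $\cD\subset\bR^2$. Then every $E_j$ has $C^{1,\kappa/2}$ boundary in $\cD$. Moreover, for each compact set $\cD'\subset\cD$ there are $N',r'>0$ such that
$$
\int_{B_r(x)}|Du|^2\le N'r^{1+\kappa}\qquad\text{for }x\in\cD',\ 0<r<r'.
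$$
In particular, $\cD'$ meets only finitely many components of the open representatives of $E_j$ and $\cD\setminus E_j$.
\end{theorem}

We deduce it from the following classification of blow-up limits.

\begin{theorem}\label{thm liou}
Let $(\bE,u)$ be a minimizer in $\bR^2$. Suppose that for some $K>0$,
\begin{equation}\label{growth}
\cF(\bE,u;\overline B)\le Kr\qquad\text{for every ball $B$ of radius $r$}.
\end{equation}
Then $u$ is constant, and each $E_j$ is empty, a half-plane, or the whole plane, up to a null set.
\end{theorem}

Some growth condition is needed, since $E_1=\bR^2$ with a linear $u$ is a minimizer.

\section{Preliminaries}\label{sec prelim}

\subsection{Notation and known results}
We write $x=(x^1,x^2)$, $B_r=B_r(0)$, and
$$
\Phi(x,r)=\frac1r\int_{B_r(x)}|Du|^2.
$$
Fix $K>0$. For $\delta\ge0$ and an open set $U$, let $\cM_\delta(U)$ be the class of pairs $(\bE,u)$ such that
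$$
\cF(\bE,u;\overline B)\le Kr,\qquad \cF(\bE,u;\overline B)\le\cF(\bF,v;\overline B)+\delta r^{1+\kappa}
$$
for every ball $B$ of radius $r$ with $\overline B\subset U$ and every competitor in $B$. The \emph{rescaling at $(x,r)$} is the pair formed by the sets $(E_j-x)/r$ and the function $r^{-1/2}u(x+r\,\cdot)$. It maps $\cM_\delta(U)$ to $\cM_{\delta r^\kappa}((U-x)/r)$, and its Dirichlet integral over $B_1$ is $\Phi(x,r)$.

We use the basic theory of sets of finite perimeter as presented in \cite{ma}. In particular, a set that minimizes perimeter in every ball of $\bR^2$ is empty, a half-plane, or the plane. We also use the following results. In (R2) and (R3), $A$ is measurable and symmetric with $\nu I\le A\le\nu^{-1}I$.

\smallskip
\noindent(R1) (Tamanini \cite{t1,t2}.) Call $E$ \emph{$b$-almost minimal} in $U\subset\bR^2$ if
$$
P(E;\overline B)\le P(F;\overline B)+br^{1+\kappa}
$$
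whenever $B$ has radius $r$, $\overline B\subset U$, and $F=E$ outside $B$. Such a set has $C^{1,\kappa/2}$ boundary in $U$. If the sets $E^k$ are $b$-almost minimal in $U$, $E^k\to E$ in $L_{1,\mathrm{loc}}(U)$, and $\partial E^k\ni y_k\to y\in U$, then $y\in\partial E$.

\smallskip
\noindent(R2) (Meyers \cite{me}.) There is $q=q(\nu)>2$ such that every weak solution of $\Div(ADv)=0$ in $B_1$ satisfies $\|Dv\|_{L_q(B_{1/2})}\le N(\nu)\|Dv\|_{L_2(B_1)}$.

\smallskip
\noindent(R3) (See \cite[Chapter 16]{aim}.) A weak solution of $\Div(ADv)=0$ in $\bR^2$ is the real part of a quasiregular map. Such a map is open or constant. Hence $v$ is constant if it is constant on a nonempty open set.

\subsection{Some auxiliary estimates}
The first two lemmas are standard when $m=1$; see \cite{lin,df,fj}.

\begin{lemma}\label{lem energy}
There is $K=K(m,\nu,\gamma_j)$ with the following property. If $(\bE,u)$ is an almost minimizer in $\cD$, then each $x_0\in\cD$ has a neighborhood $U$ with $(\bE,u)\in\cM_{\Lambda(1+K)}(U)$.
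\end{lemma}

\begin{proof}
Let $\overline{B_r(x)}\subset\cD$ with $\Lambda r^\kappa\le\delta_0\le1/2$. Take $F_j=E_j\cup B_r(x)$ for all $j$. Let $v$ solve $\Div(A_1Dv)=0$ in $B_r(x)$ with $v=u$ outside. Since $A_{\bE}\ge A_1$,
$$
\int_{B_r(x)}A_{\bE}[Du]\ge\int_{B_r(x)}A_1[Dv]+\int_{B_r(x)}A_1[D(u-v)].
$$
Also $P(F_j;\overline{B_r(x)})\le2\pi r$. Thus \eqref{almost} gives
\begin{equation}\label{fill}
\int_{B_r(x)}|D(u-v)|^2+\sum_jP(E_j;\overline{B_r(x)})\le Nr+N\delta_0\int_{B_r(x)}|Du|^2.
\end{equation}
By the interior gradient estimate for $v$, for $\tau\in(0,1/2)$ we get
$$
\Phi(x,\tau r)\le N(\tau+\delta_0/\tau)\Phi(x,r)+N/\tau.
$$
Choose $\tau$ and then $\delta_0$ so that $\Phi(x,\tau r)\le\frac12\Phi(x,r)+N$. Iterating from a fixed radius, we find that $\Phi(x,r)\le N$ for all $x$ near $x_0$ and all sufficiently small $r$, uniformly in $x$. Then \eqref{fill} bounds the perimeters by $Nr$. This proves the first inequality in the definition of $\cM$, and the second follows from \eqref{almost}.
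\end{proof}

\begin{lemma}\label{lem compact}
Let $(\bE^k,u_k)\in\cM_{\delta_k}(B_{R_k})$ with $\delta_k\to0$ and $R_k\to\infty$. After passing to a subsequence and subtracting constants from $u_k$, we have $E_j^k\to E_j$ in $L_{1,\mathrm{loc}}$ and $u_k\to u$ strongly in $W^1_{2,\mathrm{loc}}$, where $(\bE,u)\in\cM_0(\bR^2)$.
\end{lemma}

\begin{proof}
By the energy bound, we may assume that $u_k\to u$ weakly in $W^1_{2,\mathrm{loc}}$ and strongly in $L_{2,\mathrm{loc}}$. We may also assume that $|Du_k|^2dx$ converges weakly to a Radon measure $\mu$, and that $\sum_k|(E_j^k\Delta E_j)\cap B_R|<\infty$ for every $R$. Then $A_{\bE^k}\to A_{\bE}$ a.e., so $A_{\bE^k}^{1/2}Du_k\rightharpoonup A_{\bE}^{1/2}Du$. Each term of $\cF$ is therefore lower semicontinuous on open sets, and the limit satisfies \eqref{growth}.

Let $(\bF,v)$ be a competitor for $(\bE,u)$ in a ball contained in $B_r$. For a.e.\ $\rho>r$ we have $\mu(\partial B_\rho)=0$, and the sets $F_j^k=(F_j\cap B_\rho)\cup(E_j^k\setminus B_\rho)$ satisfy
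$$
P(F_j^k;\overline{B_\rho})=P(F_j;B_\rho)+o(1).
$$
For $0<s<\rho-r$, take a cut-off function $\eta\in C_0^\infty(B_\rho)$ equal to $1$ on $B_{\rho-s}$. Compare $(\bE^k,u_k)$ with $(\bF^k,\eta v+(1-\eta)u_k)$. Since $u_k\to v$ in $L_2(B_\rho\setminus B_{\rho-s})$, we obtain
$$
\limsup_k\cF(\bE^k,u_k;B_\rho)\le\cF(\bF,v;B_\rho)+N\mu(\overline{B_\rho}\setminus B_{\rho-s})+N\int_{B_\rho\setminus B_{\rho-s}}|Du|^2.
$$
Let $s\to0$. By lower semicontinuity, $(\bE,u)$ is a minimizer. The choice $(\bF,v)=(\bE,u)$ shows that each term of the energy converges. Hence $A_{\bE^k}^{1/2}Du_k$ converges strongly in $L_2(B_\rho)$, and so does $Du_k$.
\end{proof}

The next lemma removes the constraint that the sets be nested.

\begin{lemma}\label{lem nested}
Let $\bE$ be a design, $B$ a ball with $\overline B\subset\cD$, and $a,b\ge0$. Suppose that
$$
\sum_i\gamma_iP(E_i;\overline B)\le\sum_i\gamma_iP(F_i;\overline B)+a\Big|\bigcup_i(E_i\Delta F_i)\Big|+b
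$$
for all designs $\bF$ equal to $\bE$ outside $B$. Then for each $j$ and each set $F$ equal to $E_j$ outside $B$,
$$
\gamma_jP(E_j;\overline B)\le\gamma_jP(F;\overline B)+a|E_j\Delta F|+b.
$$
\end{lemma}

\begin{proof}
Write $P=P(\cdot\,;\overline B)$. It suffices to consider a set $F$ that minimizes the right-hand side of the last inequality. Put $F_i=E_i\cap F$ for $i<j$, $F_j=F$, and $F_i=E_i\cup F$ for $i>j$. This design equals $\bE$ outside $B$, and $E_i\Delta F_i\subset E_j\Delta F$ for all $i$.

For $i>j$, the set $E_i\cap F$ equals $E_j$ outside $B$, and $E_j\Delta(E_i\cap F)\subset E_j\Delta F$. The choice of $F$ gives $P(E_i\cap F)\ge P(F)$. Since $P(E_i\cup F)+P(E_i\cap F)\le P(E_i)+P(F)$, it follows that $P(F_i)\le P(E_i)$. For $i<j$ the same argument applies with unions and intersections exchanged. The conclusion now follows from the hypothesis.
\end{proof}

Let $(\bE,u)\in\cM_\delta(U)$ and $\overline{B_r(x)}\subset U$. Using competitors with $v=u$ and Lemma \ref{lem nested} with $a=0$, we get
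\begin{equation}\label{each}
P(E_j;\overline{B_r(x)})\le P(F;\overline{B_r(x)})+Nr\big(\Phi(x,r)+\delta r^\kappa\big)
\end{equation}
for every $j$ and every $F$ equal to $E_j$ outside $B_r(x)$.

\section{Comparison with laminates}\label{sec eps}

We start from the estimate for layered media in \cite{ckv,d} and \cite[Lemma 3.6]{dx2}. Its proof is short in the plane.

\begin{lemma}\label{lem lam}
Let $\bar A=\bar A(x^2)$ be measurable and symmetric with $\nu I\le\bar A\le\nu^{-1}I$. If $v\in W_2^1(B_1)$ solves $\Div(\bar ADv)=0$, then $\|Dv\|_{L_\infty(B_{1/2})}\le N(\nu)\|Dv\|_{L_2(B_1)}$.
\end{lemma}

\begin{proof}
Difference quotients in $x^1$ and the Caccioppoli inequality bound $DD_1v$ and $DD_1^2v$ in $L_2(B_{3/4})$ by $N\|Dv\|_{L_2(B_1)}$. Let $V=(\bar ADv)_2$ be the normal flux. The equation gives $D_2V=-(\bar ADD_1v)_1$. Thus $G=(D_1v,V)$ and its derivatives $D_1G$, $D_2G$, $D_1D_2G$ obey the same bound in $L_2((-\frac12,\frac12)^2)$. These four norms control $\sup|G|$ on the square. Finally, $|Dv|\le N|G|$ because $\bar A^{22}\ge\nu$.
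\end{proof}

\begin{lemma}\label{lem step}
There is $N_1$ such that for every $\tau\in(0,1/4)$ one can find $R\ge2$ with the following property. If $(\bE,u)\in\cM_\delta(B_R)$ and $\delta+\int_{B_R}|Du|^2\le1/R$, then
$$
\Phi(0,\tau)\le N_1\tau\,\Phi(0,1)+N_1\delta/\tau.
$$
\end{lemma}

\begin{proof}
Let $\eta>0$. We claim that if $R$ is large enough, there is a laminate $\bar A=\bar A(x\cdot e)$, $|e|=1$, with values in $\{A_1,\dots,A_{m+1}\}$ such that
\begin{equation}\label{close}
|\{A_{\bE}\ne\bar A\}\cap B_1|\le\eta.
\end{equation}
If not, apply Lemma \ref{lem compact} to counterexamples with $R\to\infty$. The limit belongs to $\cM_0(\bR^2)$ and has a constant potential. By \eqref{each}, its sets minimize perimeter in every ball, so each is empty, a half-plane, or the plane. Nested half-planes have parallel boundaries. The limiting medium is therefore a laminate, which contradicts the failure of \eqref{close}.

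Let $v$ solve $\Div(A_{\bE}Dv)=0$ in $B_1$ with $v=u$ outside. Comparison with $(\bE,v)$ gives
$$
\int_{B_1}|D(u-v)|^2\le N\delta,\qquad\int_{B_1}|Dv|^2\le N\Phi(0,1).
$$
Let $\bar v$ solve $\Div(\bar AD\bar v)=0$ in $B_{1/2}$ with $\bar v=v$ on $\partial B_{1/2}$. By the energy estimate, \eqref{close}, and (R2),
$$
\int_{B_{1/2}}|D(v-\bar v)|^2\le N\int_{B_{1/2}}|A_{\bE}-\bar A|^2|Dv|^2\le N\eta^{1-2/q}\Phi(0,1).
$$
Lemma \ref{lem lam}, in the frame determined by $e$, gives $\int_{B_\tau}|D\bar v|^2\le N\tau^2\Phi(0,1)$. Hence
$$
\int_{B_\tau}|Du|^2\le N(\tau^2+\eta^{1-2/q})\Phi(0,1)+N\delta.
$$
Choose $\eta$ so that $\eta^{1-2/q}=\tau^2$ and divide by $\tau$.
\end{proof}

\begin{prop}\label{prop eps}
There is $\varepsilon_0>0$ with the following property. Suppose that $(\bE,u)\in\cM_\delta(B_\rho(x_0))$ and $\Phi(x_0,\rho)+\delta\rho^\kappa<\varepsilon_0$. Then
\begin{equation}\label{decay}
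\Phi(x,r)\le N(r/\rho)^\kappa\qquad\text{for }x\in B_{\rho/2}(x_0),\ 0<r\le\rho/2.
\end{equation}
Moreover, each $E_j$ is $N\rho^{-\kappa}$-almost minimal in $B_{\rho/2}(x_0)$ and has $C^{1,\kappa/2}$ boundary there.
\end{prop}

\begin{proof}
By rescaling, assume $\rho=2$. Fix $\tau\in(0,1/4)$ with $N_1\tau\le\tau^\kappa/2$. Take $R$ from Lemma \ref{lem step} and an integer $l$ with $\tau^{-l}\ge R$. Set $N_2=\max\{2\tau^{-2l},2N_1\tau^{-2}\}$, and choose $\varepsilon_0$ with $\varepsilon_0(1+\tau^{-l}N_2)\le1/R$.

For $x\in B_1(x_0)$, let $\Phi_k=\Phi(x,\tau^k)$. We prove by induction that $\Phi_k\le N_2\varepsilon_0\tau^{k\kappa}$. For $k\le l$ this follows from $\Phi_k\le2\varepsilon_0\tau^{-k}$. Suppose it holds up to some $k\ge l$. The rescaling at $(x,\tau^k)$ belongs to $\cM_{\delta\tau^{k\kappa}}(B_R)$, and its Dirichlet integral over $B_R$ is at most $\tau^{-l}\Phi_{k-l}\le\tau^{-l}N_2\varepsilon_0$. Lemma \ref{lem step} applies and gives
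$$
\Phi_{k+1}\le\tfrac12\tau^\kappa\Phi_k+N_1\tau^{-1}\varepsilon_0\tau^{k\kappa}\le N_2\varepsilon_0\tau^{(k+1)\kappa}.
$$
This proves \eqref{decay}. The remaining assertions follow from \eqref{each} and (R1).
\end{proof}

\section{Proofs of Theorems \ref{thm reg} and \ref{thm liou}}\label{sec proofs}

\subsection{The set occupied by the weaker conductors}
In this subsection and the next, $(\bE,u)\in\cM_0(\bR^2)$. We write $A=A_{\bE}$, $A_+=A_{m+1}$, and $L=\Div(A_+D\,\cdot)$. Minimality in $u$ gives $\Div(ADu)=0$ in $\bR^2$. Define
$$
\Sigma=\{x:\ \Phi(x,r)\ge\varepsilon_0\text{ for all }r>0\}.
$$
This set is closed. Since $|Du|^2$ is locally integrable, $\cH^1(\Sigma)=0$; see \cite[Section 2.4.3]{eg}. By Proposition \ref{prop eps}, $E_m$ has $C^1$ boundary in $\bR^2\setminus\Sigma$.

Let $E$ be the open set of points $x$ such that $|B_r(x)\setminus E_m|=0$ for some $r>0$. Since $|\partial E_m|=0$, the set $E$ equals $E_m$ a.e., and its topological boundary is $\partial E_m$. Suppose that $F\supset E$ and $F=E$ outside a ball $B$. Replacing $E_m$ by $F$ and keeping everything else fixed, we obtain from \eqref{order} that
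\begin{equation}\label{outward}
\nu\int_{F\setminus E}|Du|^2\le\gamma_m\big(P(F;\overline B)-P(E;\overline B)\big).
\end{equation}

\begin{lemma}\label{lem convex}
Every connected component of $E$ is convex.
\end{lemma}

\begin{proof}
Let $T$ be an open triangle with two closed sides contained in $E$. We first show that $T\subset E$. Let $S$ be the third side and $e$ the outer unit normal on $S$. Let $\chi^{i}$ and $\chi^{o}$ be the inner and outer traces of $\chi_E$ on $S$. By \eqref{outward} with $F=E\cup T$,
$$
P(E;T)+\int_S|\chi^i-\chi^o|\,d\cH^1\le\int_S(1-\chi^o)\,d\cH^1.
$$
By the triangle inequality and the Gauss--Green formula for $1-\chi_E$ in $T$,
$$
|D\chi_E|(T)\le\int_S(1-\chi^i)\,d\cH^1=-e\cdot D\chi_E(T).
$$
Hence $D\chi_E$ is parallel to $e$ in $T$, and $\chi_E$ is constant on almost every chord of $T$ parallel to $S$. These chords end on the other two sides, near which $\chi_E=1$. Thus $|T\setminus E|=0$, which means that $T\subset E$.

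Now let $[a,b]$ and $[b,c]$ be noncollinear segments in a component $C$. Prolong them slightly beyond $a$ and $c$ inside $C$. The resulting open triangle contains the open segment $(a,c)$, so $[a,c]\subset C$. The collinear case is trivial. Any two points of $C$ are joined by a polygonal path in $C$, and induction on the number of its sides shows that $C$ is convex.
\end{proof}

\begin{lemma}\label{lem flat}
If $\partial E\setminus\Sigma$ contains a line segment, then $u$ is constant.
\end{lemma}

\begin{proof}
After a rigid motion, $E$ coincides with $\{x^2<0\}$ in a square $(-2\rho,2\rho)^2$. Take $\varphi\in C_0^\infty((-2\rho,2\rho))$ with $0\le\varphi\le1$ and $\varphi=1$ on $J=(-\rho,\rho)$. For small $s>0$, we apply \eqref{outward} to $F=E\cup\{0\le x^2<s\varphi(x^1)\}$. The perimeter increases by $O(s^2)$, so
$$
\int_{J\times(0,s)}|Du|^2=O(s^2),\qquad\text{and hence}\qquad\frac1s\int_{J\times(0,s)}|Du|=O(s^{1/2}).
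$$
Let $\zeta\in C_0^\infty(J\times J)$ and $\theta_s=\min\{1,\max\{x^2,0\}/s\}$. With $D^\perp=(-D_2,D_1)$, we have
$$
\int A_+Du\cdot D(\zeta\theta_s)=0,\qquad\int Du\cdot D^\perp(\zeta\theta_s)=0.
$$
The terms containing $D\theta_s$ tend to zero as $s\to0$. Therefore $V=\chi_{\{x^2>0\}}Du$ satisfies $\Div(A_+V)=0$ and $\operatorname{curl}V=0$ in $J\times J$. It follows that $V$ is real analytic there. Since it vanishes in the lower half of the square, it vanishes identically. Now (R3) shows that $u$ is constant.
\end{proof}

\begin{lemma}\label{lem isolated}
Suppose that $u$ is not constant and $E\ne\bR^2$. Then each component $C$ of $E$ is bounded and at positive distance from $E\setminus C$.
\end{lemma}

\begin{proof}
Let $x_0\in\partial C$. Let $r_k\to0$ or, if $C$ is unbounded, $r_k\to\infty$. We claim that $\Phi(x_0,r_k)\to0$ along a subsequence.

Parametrize by arc length a branch $\Gamma(s)$, $s\ge0$, of the convex curve $\partial C\subset\partial E$ starting at $x_0$. Its direction turns monotonically through a bounded angle. It therefore has a limit as $s\to0$ and, when $C$ is unbounded, as $s\to\infty$. In either case there is a unit vector $e$ with
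$$
\big(\Gamma(r_ks)-x_0\big)/r_k\to se\qquad\text{for every }s>0.
$$
By Lemma \ref{lem compact}, a subsequence of the rescalings $(\bE^k,u_k)$ at $(x_0,r_k)$ converges to some $(\bE^\infty,u_\infty)\in\cM_0(\bR^2)$. Let $\Sigma_\infty$ be the corresponding exceptional set.

Suppose that $y=se\notin\Sigma_\infty$. Then $\rho^{-1}\int_{B_\rho(y)}|Du_\infty|^2<\varepsilon_0$ for some $\rho>0$. By strong convergence, the same is true of $u_k$ for large $k$. By Proposition \ref{prop eps}, the sets $E_m^k$ are almost minimal in $B_{\rho/2}(y)$ with a common constant. Since $y$ is a limit of points of $\partial E_m^k$, (R1) gives $y\in\partial E_m^\infty$.

The set $\Sigma_\infty$ is closed and $\cH^1$-null, so the ray $\{se:s>0\}$ contains a segment of $\partial E_m^\infty\setminus\Sigma_\infty$. By Lemma \ref{lem flat}, $u_\infty$ is constant. The claim follows from the strong convergence of $Du_k$.

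If $C$ were unbounded, the claim with $r_k\to\infty$ and \eqref{decay} would give $\Phi(x_0,r)\le N(r/r_k)^\kappa\to0$ for every $r$. Then $u$ would be constant. So $C$ is bounded.

The claim with $r_k\to0$ gives $\partial C\cap\Sigma=\emptyset$. Each point of $\partial C$ then has a neighborhood in which $E$ is the subgraph of a $C^1$ function, hence is connected and coincides with $C$. Since $\partial C$ is compact, the lemma follows.
\end{proof}

\subsection{Translation of an isolated component}

\begin{lemma}\label{lem move}
Let $C$ be a bounded component of $E$ at positive distance from $E\setminus C$. Then $Du=0$ a.e.\ in $C$.
\end{lemma}

\begin{proof}
Choose $a_0>0$ such that $U=\{\dist(\cdot,C)<2a_0\}$ does not meet $E\setminus C$. Constants in this proof may depend on $C$ and $u$.

{\bf Step 1. The field induced by $C$.} Write
$$
A=A_+-M_1-M_2,\qquad M_1=(A_+-A)\chi_C,\qquad M_2=(A_+-A)\chi_{E\setminus C}.
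$$
By \eqref{order}, we have $\nu I\le M_1\le(1-\nu^2)A_+$ on $C$ and $M_2\ge\nu I$ on $E\setminus C$. The polarization $p=M_1Du$ belongs to $L_2$ and is supported in $\overline C$. Let $w$ be the convolution of $\Div p$ with the fundamental solution of $L$. Then
\begin{equation}\label{w}
Lw=\Div p\ \text{ in }\bR^2,\qquad Dw\in L_2(\bR^2),\qquad|D^kw(x)|=O(|x|^{-1-k})\ \text{ as }|x|\to\infty.
\end{equation}
The function $u_0=u-w$ satisfies $Lu_0=\Div(M_2Du)$. In particular, $Lu_0=0$ in $U$.

{\bf Step 2. The competitor.} For $|a|<a_0$, set
$$
E_j^a=(E_j\setminus C)\cup\big((E_j\cap C)+a\big),\qquad\psi_a=w(\cdot-a)-w.
$$
The design $\bE^a$ has the same perimeters as $\bE$ in every large ball. Its conductivity is $A^a=A_+-M_1(\cdot-a)-M_2$.

By \eqref{w}, $\psi_a=O(|x|^{-2})$ and $D\psi_a=O(|x|^{-3})$. By \eqref{growth}, $\int_{B_R}|Du|\le NR^{3/2}$. Hence $Du\cdot D\psi_a$ is integrable. Moreover, cutting off $\psi_a$ between $B_R$ and $B_{2R}$ changes the two integrals below by $O(R^{-3/2})$. Letting $R\to\infty$ in the equation for $u$ and in the minimality inequality, we obtain
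\begin{equation}\label{Delta}
\int_{\bR^2}ADu\cdot D\psi_a=0,\qquad\Delta(a):=\int_{\bR^2}\big(A^a[Du+D\psi_a]-A[Du]\big)\ge0.
\end{equation}

{\bf Step 3. The change of energy.} For $x\in C$, let $\xi_a(x)=Du_0(x+a)-Du_0(x)$. We claim that
\begin{equation}\label{identity}
\Delta(a)=-2\int_Cp\cdot\xi_a-\int_CM_1[\xi_a]-\int_{E\setminus C}M_2[D\psi_a].
\end{equation}
Put $A_0=A_+-M_2=A+M_1$. By the first relation in \eqref{Delta} and by \eqref{w},
$$
\int A_0Du\cdot D\psi_a=\int p\cdot D\psi_a=\int A_+Dw\cdot D\psi_a.
$$
Therefore
\begin{align*}
\int\big(A_0[Du+D\psi_a]-A_0[Du]\big)
&=\int\big(A_+[Dw+D\psi_a]-A_+[Dw]\big)-\int M_2[D\psi_a]\\
&=-\int M_2[D\psi_a],
\end{align*}
because $w+\psi_a$ is a translate of $w$. Next, $u+\psi_a=u_0+w(\cdot-a)$, so $D(u+\psi_a)(x+a)=Du(x)+\xi_a(x)$ for $x\in C$. It follows that
$$
\int M_1(\cdot-a)[Du+D\psi_a]-\int M_1[Du]=2\int_Cp\cdot\xi_a+\int_CM_1[\xi_a].
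$$
Subtracting this identity from the previous one gives \eqref{identity}.

{\bf Step 4. The maximum principle.} Let $H(a)=\int_Cp\cdot\xi_a$. Since $Lu_0=0$ in $U$, we have $LH=0$ in $B_{a_0}$. Also $H(0)=0$, and $H\le0$ by \eqref{Delta} and \eqref{identity}. The strong maximum principle gives $H\equiv0$. The last two integrals in \eqref{identity} must then vanish. Thus, for all $|a|<a_0$,
\begin{equation}\label{rigid}
\xi_a=0\ \text{ in }C,\qquad D\psi_a=0\ \text{ in }E\setminus C.
\end{equation}
The first relation shows that $Du_0$ equals a constant vector $\xi$ in $C$. We next prove that
\begin{equation}\label{orth}
\int_Cp\cdot\xi=0.
\end{equation}

If $E=C$, then $M_2=0$ and $Lu_0=0$ in $\bR^2$. Since $\int_{B_R}|Du_0|^2=O(R)$, the function $u_0$ is constant, and $\xi=0$.

If $E\ne C$, the second relation in \eqref{rigid} gives $D^2w=0$ on the nonempty open set $E\setminus C$. The function $w$ is analytic in $\bR^2\setminus\overline C$, which is connected because $C$ is convex and bounded. As $w$ decays at infinity, it vanishes outside $\overline C$. Testing the equation in \eqref{w} with a function equal to $\xi\cdot x$ near $\overline C$, we get $\int p\cdot\xi=\int A_+Dw\cdot\xi=0$. So \eqref{orth} holds in both cases.

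Finally, let $X=\int_CM_1[Du]$. Since $Du=Dw+\xi$ in $C$, \eqref{orth} and \eqref{w} give
$$
X=\int_Cp\cdot Dw=\int_{\bR^2}A_+[Dw].
$$
By the Cauchy--Schwarz inequality,
$$
X=\int_CM_1Du\cdot Dw\le X^{1/2}\Big((1-\nu^2)\int_{\bR^2}A_+[Dw]\Big)^{1/2}=(1-\nu^2)^{1/2}X.
$$
Hence $X=0$, and the lemma follows.
\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem \ref{thm liou}]
We show by induction on $m\ge0$ that $u$ is constant. If $m=0$, or if $E=\emptyset$, then $u$ solves an equation with constant coefficients, and \eqref{growth} makes it constant. If $E=\bR^2$, then $(E_1,\dots,E_{m-1})$ and $u$ form a minimizer for the materials $A_1,\dots,A_m$, and the induction hypothesis applies.

In the remaining case, suppose that $u$ is not constant, and let $C$ be a component of $E$. By Lemmas \ref{lem isolated} and \ref{lem move}, $Du=0$ in $C$. This contradicts (R3).

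Since $u$ is constant, \eqref{each} shows that every $E_j$ minimizes perimeter in every ball. This gives the stated form of $E_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm reg}]
Fix $x_0\in\cD$. By Lemma \ref{lem energy}, $(\bE,u)\in\cM_\delta(U)$ for some $\delta$ and some neighborhood $U$ of $x_0$. By Lemma \ref{lem compact}, the rescalings at $(x_0,r_k)$ converge to an element of $\cM_0(\bR^2)$ for some sequence $r_k\to0$. The limiting potential is constant by Theorem \ref{thm liou}. Strong convergence gives $\Phi(x_0,r_k)\to0$. Thus Proposition \ref{prop eps} applies with $\rho=r_k$ for large $k$. Since $x_0$ is arbitrary, a covering argument finishes the proof.
\end{proof}

\section{Application: Designs of least energy and least compliance}\label{sec app}

\subsection{Statement of the result}
Let $\cD\subset\bR^2$ be a bounded Lipschitz domain, $f\in L_\infty(\cD)$, and $\lambda_j\in\bR$. Set
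$$
\mathcal P(\bE)=\sum_{j=1}^m\big(\gamma_jP(E_j;\cD)+\lambda_j|E_j|\big).
$$
We consider two problems.
\begin{itemize}
\item[(I)] Minimize $\int_\cD(A_{\bE}[Du]-2fu)+\mathcal P(\bE)$ over designs $\bE$ and functions $u\in W_2^1(\cD)$ with a prescribed trace.
\item[(II)] Minimize $\int_\cD fu+\mathcal P(\bE)$ over designs $\bE$, where $u$ solves $-\Div(A_{\bE}Du)=f$ in $\cD$ with zero trace.
\end{itemize}
When $m=1$, we also allow $|E_1|$ to be prescribed. Minimizers exist by the direct method, and (I) contains \eqref{model}.

\begin{theorem}\label{thm app}
Let $(\bE,u)$ solve {\rm(I)} or {\rm(II)}. Then every $E_j$ has $C^{1,1}$ boundary in $\cD$, and $u$ is locally Lipschitz in $\cD$.
\end{theorem}

We use the gradient bound of \cite{lv,dx1}, which is also the stationary case of \cite[Theorem 2.1]{dx2}.

\smallskip
\noindent(R4) Let $h_1<\dots<h_l$ be $C^{1,\mu}$ functions of $x^1\in[-1,1]$. Let $A$ be constant on each of the regions into which their graphs divide $B_1$, with $\nu I\le A\le\nu^{-1}I$. If $-\Div(ADv)=f$ in $B_1$, then
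$$
\|Dv\|_{L_\infty(B_{1/2})}\le N\big(\|v\|_{W_2^1(B_1)}+\|f\|_{L_\infty(B_1)}\big).
$$
Here $N$ depends on $l,\mu,\nu$, and the $C^{1,\mu}$ norms of the $h_j$, but not on the distances between the graphs.

\subsection{Proof of Theorem \ref{thm app}}
In this proof, constants may depend on the data and on the minimizer.

{\bf Step 1. Reformulation.} By the dual variational principle, (II) amounts to minimizing $\int_\cD A_{\bE}^{-1}[\sigma]+\mathcal P(\bE)$ over designs and fields $\sigma\in L_2(\cD)$ with $-\Div\sigma=f$. The optimal field is $\sigma=A_{\bE}Du$. The Newtonian potential of $f$ provides $\sigma_0\in L_\infty(\cD)\cap W_2^1(\cD)$ with $-\Div\sigma_0=f$. In any ball we may write $\sigma=\sigma_0+D^\perp\psi$, and compactly supported changes of $\psi$ are admissible.

Suppose that $m=1$, $|E_1|$ is prescribed, and $\partial E_1\cap\cD\ne\emptyset$. We remove the constraint by the usual volume-fixing variation; compare \cite{ef}. Choose two balls centered on $\partial E_1$ with disjoint closures in $\cD$. In each, choose a smooth compactly supported field $Y$ with $\int_{E_1}\Div Y=1$. Transport $E_1$, together with $u$ in (I) or $\psi$ in (II), by the flow of $Y$ for time $s$. This changes $|E_1|$ by $s+O(s^2)$ and the cost by $O(|s|)$. Every sufficiently small ball misses one of the two chosen balls. So in small balls we may use unconstrained competitors, at the price of an additional term $N|E_1\Delta F_1|$.

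{\bf Step 2. Almost minimality.} Let $B$ be a small ball of radius $r$. For (I), write $\cF_B=\cF(\bE,u;\overline B)$. To verify \eqref{almost}, we need only consider competitors of energy at most $\cF_B$. By the Poincar\'e inequality, the lower-order terms then change by at most $Nr^2(1+\cF_B^{1/2})$.

For (II), define $\tilde A_j$ by $\tilde A_j[D\psi]=A_j^{-1}[D^\perp\psi]$. Listed in reverse order, these matrices satisfy \eqref{order} with a smaller $\nu$. The corresponding design is $(\cD\setminus E_m,\dots,\cD\setminus E_1)$, which has the same perimeters. Let $\cF_B$ now be the energy in $\overline B$ of this design with potential $\psi$. For competitors of no greater energy, the volume terms and the terms containing $\sigma_0$ change by at most $N(r^2+r\cF_B^{1/2})$.

In both cases the error is at most $Nr^{1/2}(r+\cF_B)$. Theorem \ref{thm reg}, applied locally with $\kappa=1/2$, shows that each $E_j$ has $C^{1,1/4}$ boundary in $\cD$.

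{\bf Step 3. The gradient bound.} In both problems, $-\Div(A_{\bE}Du)=f$. Fix $x_0\in\cD$. The sets $E_j$ with $x_0\in\partial E_j$ are nested, so they have the same tangent half-plane at $x_0$. In a suitable frame they are locally the subgraphs of $C^{1,1/4}$ functions $h_j$, nondecreasing in $j$. The other sets are empty or full near $x_0$.

Replace $h_j$ by $h_j+j\varepsilon$, and solve the resulting equation in a small ball around $x_0$ with boundary values $u$. As $\varepsilon\to0$, these solutions converge to $u$ in $W_2^1$. By (R4), their gradients are bounded near $x_0$ uniformly in $\varepsilon$. Hence $Du$ is bounded near $x_0$.

{\bf Step 4. The curvature bound.} Vary the design in a small ball $B$, keeping $u$ fixed in (I) and $\sigma$ fixed in (II). By Steps 1 and 3, the hypothesis of Lemma \ref{lem nested} holds with $a=N$ and $b=0$. Thus
$$
P(E_j;\overline B)\le P(F;\overline B)+N|E_j\Delta F|
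$$
for all $F$ equal to $E_j$ outside $B$. Take for $F$ the subgraph of $h_j+s\varphi$, where $\varphi$ is smooth with small support, and let $s\to0^\pm$. We obtain
$$
\bigg|\int\frac{h_j'}{\sqrt{1+(h_j')^2}}\,\varphi'\,dx^1\bigg|\le N\int|\varphi|\,dx^1.
$$
So $h_j'/\sqrt{1+(h_j')^2}$ is Lipschitz. Since $h_j'$ is bounded, $h_j\in C^{1,1}$. \qed

\end{document}
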